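\documentclass{article}

\usepackage{amsmath, amssymb, amsthm, hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\wtd}{\widetilde}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vrad}{vrad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{An asymptotically sharp reversal of Alexandrov's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The reverse problem for Alexandrov's inequalities asks which convex body of given volume has the largest $k$-th intrinsic volume, once each body is put in its best position. Ball showed that for surface area it is the simplex. In all other cases the extremal value has been known only up to a factor $C^k$. We prove that the simplex is asymptotically extremal in the reverse Urysohn inequality: every convex body in $\R^n$ has an affine image whose mean width is at most $1+O(1/\log n)$ times that of a regular simplex of the same volume. The same image, and its polar, satisfy asymptotically sharp reverse inequalities for all $k=o(n)$. We also determine the asymptotically optimal constant in the $MM^*$-estimate for general convex bodies. These results come from a comparison, valid in every dimension and at every scale, between the Gaussian measure of an arbitrary convex cone and that of a cube. It is proved by a maximum principle for the Cheng--Yau metric of the cone. To pass to volume we use the recently established sharp form of the slicing theorem.
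\end{abstract}

\section{Introduction}

Let $A$ be a convex body in $\R^n$, $n\gr2$, and let $W_{[k]}(A)$ be the radius of the Euclidean ball whose $k$-th intrinsic volume equals $V_k(A)$. Thus $W_{[1]}(A)=w(A)$ is the mean width and $W_{[n]}(A)=\vrad(A)$ is the volume radius. In this normalization Alexandrov's inequalities read
\begin{equation}\label{eq:Alex}
W_{[n]}(A)\ls W_{[n-1]}(A)\ls\dots\ls W_{[1]}(A),
\end{equation}
and the inequality between the outer terms is Urysohn's; see \cite{Sch}. To reverse \eqref{eq:Alex} one must allow affine images, and the problem is to determine
\[
R_{n,k}=\sup_A\ \inf_{T\in GL_n}\frac{W_{[k]}(TA)}{W_{[n]}(TA)} .
\]
Ball's reverse isoperimetric inequality \cite{Ba} says that $R_{n,n-1}$ is attained by the regular simplex $\Delta$. The simplex is the natural candidate for every $k$, but the problem is open for $1\ls k\ls n-2$ (see \cite[\S1.3.3]{PP}).

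Sharp results are available for zonoids, due to Giannopoulos, Milman and Rudelson \cite{GMR} and to Hug and Schneider \cite{HS}. Barthe \cite{Bar} proved that $\Delta$ has the largest mean width in John's position. Since it also has the largest volume in that position, this does not decide the question. For general bodies, the estimate $R_{n,1}\ls C\log n$, which comes from the work of Figiel and Tomczak-Jaegermann \cite{FTJ} and Pisier \cite{Pi}, stood for over forty years. Following work of Bizeul and Klartag \cite{BK}, the correct order $R_{n,1}\simeq\sqrt{\log n}$ was found recently by Bizeul \cite{Bi} and by Paouris and Pathak \cite{PP}. The latter authors proved more generally that
\begin{equation}\label{eq:PP}
R_{n,k}\ls C\,\frac{W_{[k]}(\Delta)}{W_{[n]}(\Delta)}\simeq\sqrt{\log\frac{en}{k}} .
\end{equation}
These are isomorphic statements. They do not distinguish the simplex from the cross-polytope, for instance. Reversals of \eqref{eq:Alex} on an almost isometric scale were studied by Paouris, Pivovarov and Valettas \cite{PPV}. They compare $W_{[1]}(A)$ with $W_{[k]}(A)$ for symmetric $A$ and $k\ls c/\beta_*(A)$, where $\beta_*(A)$ is the normalized Gaussian variance of the support function.

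Our first result solves the reverse Urysohn problem on an almost isometric scale. Let $g_1,g_2,\ldots$ be independent standard Gaussian variables and set
\[
\rho_n=\frac{\E\max_{i\ls n+1}|g_i|}{\E\max_{i\ls n+1}g_i}.
\]

\begin{theorem}\label{thm:main1}
Every convex body $A$ in $\R^n$ has an affine image $\wtd A$ such that
\begin{equation}\label{eq:main1}
\frac{w(\wtd A)}{\vrad(\wtd A)}\ls\rho_n\,\frac{w(\Delta)}{\vrad(\Delta)}
\ls\left(1+\frac{C}{\log n}\right)\frac{w(\Delta)}{\vrad(\Delta)},
\end{equation}
where $C$ is an absolute constant.
\end{theorem}

If $A$ is a simplex, the left-hand side is never smaller than $w(\Delta)/\vrad(\Delta)$. Hence the simplex is extremal up to a factor that tends to one, and
\[
R_{n,1}=(1+o(1))\sqrt{\frac{4\pi}{e}\log n}.
\]
The first inequality in \eqref{eq:main1} has a simple geometric form. If $A$ has the same volume as a facet of the cross-polytope $B_1^{n+1}$, then it has a volume-preserving affine image with $V_1(\wtd A)\ls V_1(B_1^{n+1})$. The exact reverse Urysohn inequality would replace the cross-polytope here by that facet.

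The same position serves for the other intrinsic volumes and for the polar body.

\begin{theorem}\label{thm:main2}
The image $\wtd A$ in Theorem \ref{thm:main1} can be chosen with the origin in its interior so that, for $L=\wtd A$ and for $L=\wtd A^\circ$, and for all $1\ls k\ls n$,
\[
\frac{W_{[k]}(L)}{W_{[n]}(L)}\ls
\left(1+C\,\frac{\log\log(8n/k)}{\log(8n/k)}\right)\frac{W_{[k]}(\Delta)}{W_{[n]}(\Delta)} .
\]
\end{theorem}

This contains \eqref{eq:PP}, and it shows that the simplex attains $R_{n,k}$ asymptotically whenever $k=o(n)$.

To describe the position, regard $A$ as a base of a convex cone in $\R^N$, $N=n+1$. By a theorem of Cheng and Yau \cite{CY}, an open convex cone $\Omega\subseteq\R^N$ whose closure contains no line carries a unique smooth convex function $F$ with
\begin{equation}\label{eq:MA}
\det\nabla^2F=e^{2F},\qquad F\to+\infty\ \text{ at }\partial\Omega .
\end{equation}
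We call such a cone \emph{proper}. The function $F$ is its \emph{canonical barrier} \cite{Hi,Fo}, and our position is obtained by taking the Hessian of $F$ at a suitable point as the Euclidean structure. The main step is the following comparison for the standard Gaussian measure $\gamma_N$.

\begin{theorem}\label{thm:cone}
Let $\Omega\subseteq\R^N$ be a proper cone with canonical barrier $F$, and let $\xi\in\Omega$ satisfy $\nabla^2F(\xi)=I$. Then for all $t>0$,
\[
\gamma_N(\Omega-t\xi)\gr\gamma_N\big([-t,t]^N\big).
\]
\end{theorem}

For the positive orthant, $F(y)=-\sum\log y_i$ and $\xi=(1,\dots,1)$, and the left-hand side is $\gamma_N([-t,\infty)^N)$. So, however complicated its boundary, a cone loses no more Gaussian measure than the orthant does when each of its $N$ constraints is made two-sided.

We prove Theorem \ref{thm:cone} by letting the covariance $\Sigma$ of the Gaussian vary together with a point $y\in\Omega$. We compare a centered version of the Gaussian measure of $\Omega-y$ with a function of the eigenvalues of $\Sigma\nabla^2F(y)$. Where the difference is extremal, the first-order condition in $\Sigma$ determines the Hessian in $y$ of the Gaussian term. Calabi's curvature estimate \cite{Ca} bounds the Laplacian of the other term, and the two expressions match exactly. Differentiating a sum of functions of eigenvalues is a familiar device in Eldan's stochastic localization \cite{El}, on which \cite{BK,Bi,PP} rely. Calabi's estimate plays the role that bounds on third moments, such as those of \cite{CK}, play there. The passage from the cone to the volume of its base rests on the link between Laplace transforms of cones and isotropic constants, due to Klartag \cite{Kl}.

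The canonical barrier is compatible with duality, so Theorem \ref{thm:cone} controls a body and its polar at once. Bizeul \cite{Bi} and Paouris and Pathak \cite{PP} showed that every convex body has a position with $w(\wtd A)w(\wtd A^\circ)\ls C\log n$. The simplex shows that this order is optimal \cite{BLPS}. We obtain the asymptotically sharp form.

\begin{corollary}\label{cor:MM}
Every convex body $A$ in $\R^n$ has an affine image $\wtd A$, with the origin in its interior, such that
\[
w(\wtd A)\,w(\wtd A^\circ)\ls\rho_n^2\,w(\Delta)\,w(\Delta^\circ)=(2+o(1))\log n,
\]
where $\Delta$ is centered at the origin. If $A$ is a simplex, the left-hand side is at least $w(\Delta)w(\Delta^\circ)$ for every such image.
\end{corollary}

Theorem \ref{thm:cone} and Corollary \ref{cor:MM} rely only on classical results. Theorems \ref{thm:main1} and \ref{thm:main2} use, in addition and at a single point, the sharp slicing theorem from the recent preprint \cite{OAI}, stated below as Theorem \ref{thm:entropy}. We do not remove the factor $\rho_n$, so exact extremality of the simplex remains open; Remark \ref{rem:exact} shows where the factor enters.

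Section \ref{sec:notation} fixes notation and states the results that we quote. Section \ref{sec:tools} contains lemmas on the canonical barrier, on Gaussian measure and on the simplex. The main results are proved in Section \ref{sec:proofs}.

\section{Notation and background material}\label{sec:notation}

We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the Euclidean inner product and norm, $\|\cdot\|$ for the operator norm, and $\omega_N$ for the volume of the unit ball of $\R^N$. Symmetric matrices are ordered as quadratic forms. The letters $c,C$ denote positive absolute constants, which may change from line to line. We denote by $g$ a standard Gaussian vector and by $\gamma_\Sigma$ the centered Gaussian measure with covariance $\Sigma$. The standard normal density and distribution function are $\varphi$ and $\Phi$, and $\Psi=1-\Phi$.

For a compact convex set $K$, the support function is $h_K(x)=\max_{y\in K}\langle x,y\rangle$. For a body in $\R^n$, $w(K)$ is the average of $h_K$ over $S^{n-1}$, and $K^\circ=\{h_K\ls1\}$. Intrinsic volumes do not depend on the ambient space. It is convenient to normalize them as
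\[
v_k(K)=(2\pi)^{-k/2}\,k!\,V_k(K).
\]
Then $v_1(K)=\E h_K(g)$. The sequence $(v_k)$ is log-concave with $v_0=1$ \cite{Ch,Mc}, so
\begin{equation}\label{eq:monotone}
k\mapsto v_k(K)^{1/k}\quad\text{is non-increasing.}
\end{equation}
For $K\subseteq\R^N$ and $\alpha>0$, Hadwiger's formula for the Wills functional \cite{Ha} reads
\begin{equation}\label{eq:Wills}
\sum_{k\gr0}\frac{v_k(K)\alpha^k}{k!}=(2\pi)^{-N/2}\int_{\R^N}e^{-\dist(x,\alpha K)^2/2}\,dx .
\end{equation}
We also use the functional Santal\'o inequality \cite{AKM,Le}. If $f:\R^N\to\R$ is convex, $e^{-f}$ is integrable with barycenter at the origin, and $f^*$ is the Legendre transform of $f$, then
\begin{equation}\label{eq:Santalo}
\int e^{-f}\int e^{-f^*}\ls(2\pi)^N .
\end{equation}

Whenever convex bodies in $\R^n$ are involved, $N=n+1$. We take $\Delta$ to be the convex hull of the standard basis of $\R^N$. When we view it as a body in $\R^n$, its centroid is the origin. Thus
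\[
V_n(\Delta)=\frac{\sqrt N}{n!},\qquad v_1(\Delta)=\E\max_{i\ls N}g_i,\qquad \Delta^\circ=-N\Delta .
\]

The dual $\Omega^*$ of a proper cone $\Omega$ is the interior of $\{z:\langle z,y\rangle\gr0\text{ for all }y\in\Omega\}$. In the next statement, existence and uniqueness are due to Cheng and Yau \cite{CY}, and (iii) goes back to Calabi \cite{Ca}. For this formulation see Hildebrand \cite{Hi} and Fox \cite{Fo}.

\begin{theorem}\label{thm:CY}
For every proper cone $\Omega\subseteq\R^N$, problem \eqref{eq:MA} has a unique smooth convex solution $F=F_\Omega$. It has the following properties.
\begin{enumerate}
\item[(i)] $F_{T\Omega}(Ty)=F_\Omega(y)-\log|\det T|$ for $T\in GL_N$. In particular, $F(sy)=F(y)-N\log s$ for $s>0$.
\item[(ii)] The map $-\nabla F$ is a diffeomorphism of $\Omega$ onto $\Omega^*$, and $F_{\Omega^*}(z)=F^*(-z)+N$.
\item[(iii)] The Riemannian metric $\nabla^2F$ on $\Omega$ has non-positive Ricci curvature.
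\end{enumerate}
\end{theorem}

The last ingredient is the entropy form of the statement that simplices maximize the isotropic constant \cite{OAI}.

\begin{theorem}\label{thm:entropy}
Every log-concave probability density $f$ on $\R^N$ satisfies
\[
-\int f\log f\gr N+\frac12\log\det{\rm Cov}(f).
\]
\end{theorem}

\section{Geometric and probabilistic tools}\label{sec:tools}

Throughout this section $\Omega\subseteq\R^N$ is a proper cone, $F$ is its canonical barrier and $H=\nabla^2F$. Subscripts on $F$ denote partial derivatives.

\subsection{Derivatives of the canonical barrier}

By Theorem \ref{thm:CY}(i), a linear change of variables makes $H$ the identity at any given point.

\begin{lemma}\label{lem:barrier}
Let $y\in\Omega$ satisfy $H(y)=I$. Then the following hold at $y$.
\begin{enumerate}
\item[(a)] $F=0$, $\nabla F=-y$ and $|y|^2=N$. Moreover, $y\in\Omega^*$ and $\nabla^2F_{\Omega^*}(y)=I$.
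\item[(b)] $\sum_kF_{iikk}=2+\sum_{k,l}F_{ikl}^2$ for every $i$.
\item[(c)] $\sum_{k,l}F_{ikl}^2\ls4$ for every $i$.
\item[(d)] The open unit ball centered at $y$ lies in $\Omega\cap\Omega^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating the homogeneity relation gives
\[
\langle\nabla F,y\rangle=-N,\qquad Hy=-\nabla F,\qquad \sum_kF_{ilk}y_k=-2F_{il}.
\]
Together with \eqref{eq:MA} and Theorem \ref{thm:CY}(ii), this proves (a). Differentiating $\log\det H=2F$ once gives $\sum_lF_{kll}=2F_k=-2y_k$. Differentiating it twice gives (b). The Ricci tensor of a Hessian metric, at a point where the metric is the identity, satisfies
\[
{\rm Ric}_{ii}=\frac14\sum_{k,l}\big(F_{ikl}^2-F_{iik}F_{kll}\big).
\]
By the identities above, this equals $\frac14\sum_{k,l}F_{ikl}^2-1$. So (c) follows from Theorem \ref{thm:CY}(iii).

By (c) and linear invariance, the restriction $f$ of $F$ to any line satisfies $|f'''|\ls2(f'')^{3/2}$. That is, $(f'')^{-1/2}$ is $1$-Lipschitz. If $f(s)=F(y+s\theta)$ with $|\theta|=1$, then $f''(s)\ls(1-s)^{-2}$ for $0\ls s<1$, as long as $y+s\theta\in\Omega$. Since $F$ blows up at $\partial\Omega$, the line cannot leave $\Omega$ before $s=1$. By (a), the same argument applies to $\Omega^*$.
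\end{proof}

To ensure that extrema are attained, we use a penalty in the manner of the Omori--Yau maximum principle. Fix $\zeta\in\Omega^*$. The function $F(y)+N\log\langle\zeta,y\rangle$ is homogeneous of degree zero, and it tends to $+\infty$ at the relative boundary of the bounded slice $\{y\in\Omega:\langle\zeta,y\rangle=1\}$. Let $\psi$ be this function minus its minimum. Then
\begin{equation}\label{eq:psi}
\psi\gr0,\qquad\nabla^2\psi\ls H,
\end{equation}
and the sublevel sets of $\psi$ in the slice are compact.

\subsection{A centered Gaussian functional}

For $x\in\R^N$, $y\in\Omega$ and a positive definite matrix $\Sigma$, set $u(x,\Sigma)=-\log\gamma_\Sigma(\Omega-x)$ and
\begin{equation}\label{eq:J1}
J(y,\Sigma)=\sup_{x\in\R^N}\Big\{u(x,\Sigma)-\frac12\langle\Sigma^{-1}(x-y),x-y\rangle\Big\}.
\end{equation}
The substitution $x=y+\Sigma\theta$ turns this into
\begin{equation}\label{eq:J2}
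e^{-J(y,\Sigma)}=\inf_{\theta\in\R^N}\int_{\Omega-y}e^{\langle\theta,z\rangle}\,d\gamma_\Sigma(z).
\end{equation}
We also write
\[
\Lambda=\Lambda(y,\Sigma)=\Sigma^{1/2}H(y)\Sigma^{1/2}.
\]
Both $J$ and the eigenvalues of $\Lambda$ are unchanged when $(\Omega,y,\Sigma)$ is replaced by $(T\Omega,Ty,T\Sigma T^{\top})$. In particular, they are invariant under $(y,\Sigma)\mapsto(sy,s^2\Sigma)$ for $s>0$.

\begin{lemma}\label{lem:J}
The function $J$ is smooth. For each $(y,\Sigma)$ there is a matrix $\Gamma$ with $0<\Gamma\ls\Sigma$ such that
\begin{equation}\label{eq:Jder}
\nabla_\Sigma J=\frac12\big(\Sigma^{-1}-\Sigma^{-1}\Gamma\Sigma^{-1}\big),\qquad
\nabla_y^2J=\Gamma^{-1}-\Sigma^{-1}.
\end{equation}
Moreover, $J(y,\Sigma)\ls\kappa(\|\Lambda\|)$, where $\kappa(\lambda)=-\log\Prob(\lambda|g|^2<1)$.
\end{lemma}

\begin{proof}
As a function of $\theta$, the integral in \eqref{eq:J2} has positive definite Hessian. It tends to infinity with $|\theta|$, because the origin is an interior point of $\Omega-y$. So there is a unique minimizer, and it depends smoothly on $(y,\Sigma)$. Let $x$ be the corresponding maximizer in \eqref{eq:J1}, and let $X$ be the vector $x+\Sigma^{1/2}g$ conditioned to lie in $\Omega$. The law of $X-y$ is proportional to the measure $e^{\langle\theta,z\rangle}d\gamma_\Sigma(z)$ on $\Omega-y$. The optimality of $\theta$ says that $\E X=y$.

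Let $\Gamma={\rm Cov}(X)>0$. Then $\nabla_x^2u=\Sigma^{-1}-\Sigma^{-1}\Gamma\Sigma^{-1}$. By Pr\'ekopa's theorem $u$ is convex in $x$, so $\Gamma\ls\Sigma$.

First derivatives of $J$ may be computed with the optimizer held fixed. Differentiating the Gaussian density in \eqref{eq:J2} gives the first formula in \eqref{eq:Jder}. From \eqref{eq:J1} we get $\nabla_yJ=\Sigma^{-1}(x-y)$. The Jacobian of the map $x\mapsto\E X$ is $\Gamma\Sigma^{-1}$, so $\partial x/\partial y=\Sigma\Gamma^{-1}$. This gives the second formula.

Finally, by Lemma \ref{lem:barrier}(d), $\Omega-y$ contains the ellipsoid $\mathcal E=\{z:\langle H(y)z,z\rangle<1\}$. Since $\mathcal E$ is symmetric, the integral in \eqref{eq:J2} is at least $\gamma_\Sigma(\mathcal E)=\Prob(\langle\Lambda g,g\rangle<1)$.
\end{proof}

The relations \eqref{eq:Jder} are the Legendre transform of the heat equation, known in physics as Wetterich's equation \cite{We}. We work with $J$ rather than $u$ because they contain no gradient term.

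\subsection{The one-dimensional profile}

For $t>0$, put
\[
u_0(t)=-\log(2\Phi(t)-1),\qquad\mu=-u_0'=\frac{2\varphi}{2\Phi-1},\qquad r=t+\mu,\qquad a=\mu r .
\]
Direct differentiation gives
\begin{equation}\label{eq:ODEt}
u_0''=-\mu'=a,\qquad r'=1-a,\qquad a'=\mu(1-a)-ar .
\end{equation}
We have $a\to\infty$ as $t\to0$ and $a\to0$ as $t\to\infty$, and $a'<0$ wherever $a=1$. Hence there is a unique $t_*$ with $a(t_*)=1$. Moreover, $a>1$ on $(0,t_*)$ and $0<a<1$ on $(t_*,\infty)$. So $r$ attains its minimum $r_*$ at $t_*$ and then increases to infinity.

On $[t_*,\infty)$ we may therefore use $p=r^2$ or $\lambda=r^{-2}$ as the variable. With $\lambda_*=r_*^{-2}$, define $j:(0,\lambda_*]\to\R$ by
\begin{equation}\label{eq:j}
j\big(r(t)^{-2}\big)=u_0(t)-\frac{\mu(t)^2}{2},\qquad t\gr t_* .
\end{equation}
From now on we regard $a$ as a function of $p\in[r_*^2,\infty)$, and a dot denotes $d/dp$.

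\begin{lemma}\label{lem:profile}
We have $8/3\ls r_*^2\ls4$. The function $j$ is $C^1$ on $(0,\lambda_*]$ and smooth on $(0,\lambda_*)$, and $a$ is decreasing in $p$. For $p=1/\lambda$,
\begin{equation}\label{eq:ODEp}
\lambda j'(\lambda)=\frac a2,\qquad\text{and}\qquad a-2p\dot a=\frac{pa}{1-a}\quad\text{if }p>r_*^2.
\end{equation}
Moreover,
\begin{equation}\label{eq:decay}
\sqrt{2p/\pi}\;e^{-p/2}\ls a\ls C\sqrt p\,e^{-p/2},\qquad 0<j(\lambda)\ls Ce^{-p/2}.
\end{equation}
\end{lemma}

\begin{proof}
Integration by parts shows that $1-t\mu$ is the conditional expectation of $g_1^2$ given $|g_1|<t$. This lies between $0$ and $t^2/3$, so
\[
\frac{2t}3+\frac1t\ls r\ls t+\frac1t .
\]
The bounds on $r_*$ follow. By \eqref{eq:ODEt}, the derivative of \eqref{eq:j} with respect to $r$ is $-\mu$, and
\begin{equation}\label{eq:adot}
\dot a=-\frac a2\left(\frac1{1-a}-\frac1p\right)<0 .
\end{equation}
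This proves \eqref{eq:ODEp} and the regularity of $j$. Next, $\mu\gr2\varphi(t)\gr2\varphi(r)$, which is the lower bound for $a$. For $t\gr t_*$ we have $t^2=(r-\mu)^2\gr p-2a\gr p-2$, and so $\mu\ls Ce^{-p/2}$. This gives the upper bound for $a$. Integrating $\mu$ with respect to $r$ from infinity gives the bounds for $j$.
\end{proof}

The next lemma is what allows us to pass from scalars to matrices that need not commute. For $p_1,p_2>r_*^2$ set
\[
Q(p_1,p_2)=-(p_1+p_2)\,\frac{a(p_1)-a(p_2)}{p_1-p_2},\qquad Q(p,p)=-2p\,\dot a(p)>0 .
\]

\begin{lemma}\label{lem:Q}
For all $p_1,p_2>r_*^2$ we have $Q(p_1,p_2)\ls\frac12\big(Q(p_1,p_1)+Q(p_2,p_2)\big)$.
\end{lemma}

\begin{proof}
Let $b(p)=pa(p)$. The assertion is equivalent to
\[
\frac{b(p_1)-b(p_2)}{p_1-p_2}\gr\frac{\dot b(p_1)+\dot b(p_2)}2 ,
\]
so it suffices to prove that $\dot b$ is concave. Put
\[
q=\frac1p,\qquad m=\frac1{1-a},\qquad s=m-q,\qquad z=m(m-1).
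\]
By \eqref{eq:adot},
\[
\dot a=-\frac{as}2,\qquad\dot q=-q^2,\qquad\dot s=q^2-\frac{zs}2,\qquad\dot z=-\frac{(2m-1)zs}2 .
\]
Hence $4\ddot a/a=s^2+zs-2q^2$ and
\[
-8\,\dddot a/a=s^3-6q^2s-8q^3+z\big[(2m+2)s^2+zs-2q^2\big].
\]
Since $\dddot b=p\,\dddot a+3\ddot a$, we obtain $-8\,\dddot b/b=P(m,q)$, where
\[
P(m,q)=s^3-6qs^2-6q^2s+4q^3+z\big[(2m+2)s^2+zs-6qs-2q^2\big].
\]
We show that $(m,q)$ stays in the region
\begin{equation}\label{eq:region}
m\gr1,\qquad q>0,\qquad m\gr\frac34+2q,
\end{equation}
and that $P>0$ throughout this region.

\smallskip
\noindent\emph{Step 1: \eqref{eq:region} holds.} Only the last inequality needs proof, and only for $8/3\ls p<8$. There it is equivalent to $a\gr(8-p)/(8+3p)$. By \eqref{eq:decay} it is enough to show that
\[
G(p):=\sqrt{2p/\pi}\;e^{-p/2}\,\frac{8+3p}{8-p}\gr1 .
\]
We have $G(8/3)^2=(48/\pi)e^{-8/3}>1$, since $48/\pi>15>e^{8/3}$. The inequality $1/x\gr2/x_0-x/x_0^2$, with $x_0=4$, $18$ and $4$ in turn, gives
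\[
\frac{\dot G}{G}=\frac1{2p}+\frac3{8+3p}+\frac1{8-p}-\frac12
\gr\Big(\frac14-\frac p{32}\Big)+\Big(\frac7{27}-\frac p{36}\Big)+\frac p{16}-\frac12>0 .
\]

\smallskip
\noindent\emph{Step 2: $P$ decreases in $q$ on the region \eqref{eq:region}.} For fixed $m$,
\[
\frac{\partial P}{\partial q}=18q^2-9s^2-z\big[(4m+10)s+z-2q\big].
\]
In the region we have $s\gr q+3/4$, so the bracket is at least $12q$. If $q\ls1/4$, then $s\gr4q$ and the derivative is negative. If $q\gr1/4$, then $z\gr m-1\gr2q-1/4\gr q$, and the derivative is at most $18q^2-9q^2-12q^2<0$.

\smallskip
\noindent\emph{Step 3: $P>0$ on the line $m=3/4+2q$.} Write $m=1+x/4$ with $x\gr0$. Then $q=(1+x)/8$, $s=(7+x)/8$ and $z=x(4+x)/16$. Expanding,
\begin{align*}
512\,P&=\big(11-309x-111x^2-7x^3\big)+\Big(2x+\frac{x^2}2\Big)\Big(152+\frac{85}2x+\frac{17}2x^2+x^3\Big)\\
&=11-5x+50x^2+\frac{125}4x^3+\frac{25}4x^4+\frac12x^5 .
\end{align*}
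This is positive, because $11-5x+50x^2$ has no real root.
\end{proof}

\subsection{Intrinsic volumes of the simplex}

The following facts are classical. We include short proofs.

\begin{lemma}\label{lem:simplex}
Let $1\ls k\ls n$.
\begin{enumerate}
\item[(a)] $\rho_n\ls1+C/\log n$.
\item[(b)] $v_k(\Delta)^{1/k}\gr\max\big\{(2\pi)^{-1/2},\ \Psi^{-1}\big(\frac{k+1}{n+2}\big)\big\}$.
\item[(c)] Every $n$-simplex $S$ satisfies $W_{[k]}(S)/W_{[n]}(S)\gr W_{[k]}(\Delta)/W_{[n]}(\Delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $M=\max_{i\ls N}g_i$ and $M'=\max_{i\ls N}(-g_i)$. Then
\[
\E\max_{i\ls N}|g_i|=\E M+\tfrac12\E|M-M'|\ls\E M+\sqrt{{\rm Var}(M)} .
\]
Thus $\rho_n\ls1+\sqrt{\beta_*}$, where $\beta_*={\rm Var}(M)/(\E M)^2$ is the parameter of \cite{PPV} for the set $\Delta\subseteq\R^N$. It remains to recall that $\E M\gr c\sqrt{\log N}$ and ${\rm Var}(M)\ls C/\log N$; see \cite{BT}.

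(b) The first bound follows from \eqref{eq:monotone}, since $v_n(\Delta)=\sqrt N(2\pi)^{-n/2}$. For the second, recall that $V_k(\Delta)$ is the sum over the $k$-faces of volume times external angle. Each of the $\binom N{k+1}$ faces has volume $\sqrt{k+1}/k!$ and external angle $\E\,\Phi(g_1/\sqrt{k+1})^{N-k-1}$. Therefore
\[
v_k(\Delta)=(k+1)\binom N{k+1}\int_\R\varphi^{k+1}\Phi^{N-k-1}=\E\left(\frac{\varphi(Y)}{\Psi(Y)}\right)^k,
\]
where $Y$ is the $(k+1)$-st largest of $g_1,\dots,g_N$. As $\varphi(t)/\Psi(t)\gr t_+$, we get $v_k(\Delta)^{1/k}\gr\E Y_+$. Now $\E\Psi(Y)=(k+1)/(N+1)$, and $(\Psi^{-1})_+$ is convex on $(0,1)$. Jensen's inequality completes the proof.

(c) Consider the simplices of the same volume as $S$ for which $V_k$ and $V_{n-1}$ are no larger than for $S$. Up to translation they form a compact family. Choose one of least surface area. Steiner symmetrization in the direction of an edge produces a simplex and does not increase $V_k$. It strictly decreases surface area unless the simplex is symmetric about the hyperplane that bisects this edge orthogonally \cite[Ch.~10]{Sch}. So the chosen simplex has all these symmetries, and it is regular.
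\end{proof}

\section{Gaussian measure of cones and reverse inequalities}\label{sec:proofs}

We first prove a version of Theorem \ref{thm:cone} in which the covariance may vary. We then transfer it to convex bodies.

\subsection{The maximum principle}

As before, $\Omega\subseteq\R^N$ is a proper cone. If $\lambda_1,\dots,\lambda_N$ are the eigenvalues of $\Lambda$, we write $p_i=1/\lambda_i$ and $a_i=a(p_i)$.

\begin{proposition}\label{prop:laplace}
Suppose that $H(y)=I$ and $\Sigma=\diag(\lambda_1,\dots,\lambda_N)$, with $0<\lambda_i<\lambda_*$ for all $i$. Then at $(y,\Sigma)$,
\[
\sum_k\frac{\partial^2}{\partial y_k^2}\Tr j(\Lambda)\ls\sum_i\frac{p_ia_i}{1-a_i}.
\]
\end{proposition}

\begin{proof}
The entries of $\Lambda$ are $\sqrt{\lambda_i\lambda_l}\,F_{il}$. The standard formula for the second derivative of a trace function gives
\[
\frac{\partial^2}{\partial y_k^2}\Tr j(\Lambda)=\sum_i\lambda_ij'(\lambda_i)F_{iikk}
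+\sum_{i,l}\frac{j'(\lambda_i)-j'(\lambda_l)}{\lambda_i-\lambda_l}\,\lambda_i\lambda_lF_{ilk}^2 .
\]
Here difference quotients at equal arguments are read as derivatives. Let $\tau_{il}=\frac14\sum_kF_{ilk}^2$. These numbers are non-negative and symmetric in $i$ and $l$. By Lemma \ref{lem:barrier}(c), $\sum_l\tau_{il}\ls1$ for every $i$.

Sum over $k$, and use Lemma \ref{lem:barrier}(b) and $\lambda_ij'(\lambda_i)=a_i/2$. This yields
\begin{align*}
\sum_k\frac{\partial^2}{\partial y_k^2}\Tr j(\Lambda)
&=\sum_ia_i+\sum_{i,l}\tau_{il}\left(a_i+a_l+2\,\frac{\lambda_la_i-\lambda_ia_l}{\lambda_i-\lambda_l}\right)\\
&=\sum_ia_i+\sum_{i,l}\tau_{il}\,Q(p_i,p_l).
\end{align*}
By Lemma \ref{lem:Q}, the last sum is at most
\[
\sum_iQ(p_i,p_i)\sum_l\tau_{il}\ls\sum_iQ(p_i,p_i)=-2\sum_ip_i\,\dot a(p_i).
\]
The second identity in \eqref{eq:ODEp} completes the proof.
\end{proof}

\begin{theorem}\label{thm:aniso}
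Let $y\in\Omega$ and $\Sigma>0$ satisfy $\|\Lambda(y,\Sigma)\|\ls\lambda_*$. Then
\[
J(y,\Sigma)\ls\Tr j\big(\Lambda(y,\Sigma)\big).
\]
\end{theorem}

\begin{proof}
Let $\mathcal D$ be the set of all such pairs $(y,\Sigma)$. Fix $0<\delta\ls1$. For $0<\eta\ls\delta/4$, define on $\mathcal D$ the continuous function
\[
\Theta_\eta(y,\Sigma)=J(y,\Sigma)-(1+\delta)\Tr j(\Lambda)+\eta\log\det(\Lambda/\lambda_*)-\eta\,\psi(y).
\]
We will show that
\begin{equation}\label{eq:goal}
\limsup_{\eta\to0}\ \sup_{\mathcal D}\Theta_\eta\ls0 .
\end{equation}
The theorem follows on fixing $(y,\Sigma)$ and letting first $\eta$ and then $\delta$ tend to zero.

\smallskip
\noindent\emph{Step 1: the supremum is attained.} The last three terms of $\Theta_\eta$ are non-positive, and $J\ls\kappa(\lambda_*)$ by Lemma \ref{lem:J}. Hence on a superlevel set of $\Theta_\eta$, the function $\psi$ is bounded above and the eigenvalues of $\Lambda$ are bounded away from zero. Since $\Theta_\eta$ is invariant under $(y,\Sigma)\mapsto(sy,s^2\Sigma)$, we may restrict to $\langle\zeta,y\rangle=1$. There the superlevel sets are compact.

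Let $(y,\Sigma)$ be a maximizer. After a linear change of variables, which preserves \eqref{eq:psi}, we may assume that $H(y)=I$ and $\Sigma=\diag(\lambda_1,\dots,\lambda_N)$.

\smallskip
\noindent\emph{Step 2: the first-order condition in $\Sigma$.} By \eqref{eq:Jder} and \eqref{eq:ODEp},
\[
2\lambda_i\,\frac{\partial\Theta_\eta}{\partial\lambda_i}=1-\frac{\Gamma_{ii}}{\lambda_i}-(1+\delta)a_i+2\eta .
\]
If $\lambda_i=\lambda_*$, then $a_i=1$ and this left derivative is negative. Decreasing $\lambda_i$ would then increase $\Theta_\eta$, which is impossible. So $\|\Lambda\|<\lambda_*$, the function $\Theta_\eta$ is smooth near $(y,\Sigma)$, and $\nabla_\Sigma\Theta_\eta=0$. Since $H(y)=I$, this condition reads
\[
\tfrac12\big(\Sigma^{-1}-\Sigma^{-1}\Gamma\Sigma^{-1}\big)=(1+\delta)j'(\Sigma)-\eta\Sigma^{-1}.
\]
Thus $\Gamma$ is diagonal, with
\[
\Gamma_{ii}=\lambda_i(1-\wtd a_i),\qquad\wtd a_i:=(1+\delta)a_i-2\eta .
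\]
From $0<\Gamma\ls\Sigma$ we get $0\ls\wtd a_i<1$, and hence
\begin{equation}\label{eq:arange}
\eta\ls a_i\ls1-\frac\delta4 .
\end{equation}
Write $\chi(x)=x/(1-x)$. The second formula in \eqref{eq:Jder} now gives
\[
\Tr\nabla_y^2J=\sum_ip_i\,\chi(\wtd a_i).
\]

\smallskip
\noindent\emph{Step 3: the second-order condition in $y$.} By \eqref{eq:MA}, $\log\det\Lambda=\log\det\Sigma+2F$. So, by \eqref{eq:psi}, the last two terms of $\Theta_\eta$ together have Laplacian at least $2\eta N-\eta N\gr0$ at $y$. Since $\Tr\nabla_y^2\Theta_\eta\ls0$, Proposition \ref{prop:laplace} implies that
\[
\sum_ip_i\big[\chi(\wtd a_i)-(1+\delta)\chi(a_i)\big]\ls0 .
\]
By the convexity of $\chi$,
\[
\chi(\wtd a_i)-(1+\delta)\chi(a_i)\gr\frac{\delta a_i-2\eta}{(1-a_i)^2}-\frac{\delta a_i}{1-a_i}=\frac{\delta a_i^2-2\eta}{(1-a_i)^2}.
\]
By \eqref{eq:decay} and \eqref{eq:arange}, we have $1\ls p_i\ls C\log(1/\eta)$. Therefore
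\[
\delta\sum_ia_i^2\ls2\eta\sum_i\frac{p_i}{(1-a_i)^2}\ls\frac{CN}{\delta^2}\,\eta\log\frac1\eta .
\]

\smallskip
\noindent\emph{Step 4: conclusion.} As $\eta\to0$, the numbers $a_i$ at the maximizer all tend to zero. Since $a$ is positive and decreasing in $p$, every $p_i$ tends to infinity. That is, $\|\Lambda\|\to0$ at the maximizer. By Lemma \ref{lem:J},
\[
\sup_{\mathcal D}\Theta_\eta\ls J(y,\Sigma)\ls\kappa(\|\Lambda\|)\longrightarrow0 .
\]
This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
We have $|\xi|^2=N$ and $H(r\xi)=r^{-2}I$. For any $r\gr r_*$, formula \eqref{eq:J1} and Theorem \ref{thm:aniso} give
\[
-\log\gamma_N(\Omega-t\xi)\ls J(r\xi,I)+\frac N2(r-t)^2\ls N\Big[j(r^{-2})+\frac12(r-t)^2\Big].
\]
If $t\gr t_*$, take $r=t+\mu(t)$. By \eqref{eq:j}, the bracket then equals $u_0(t)$. If $0<t<t_*$, take $r=r_*$. The bracket is then a quadratic function of $t$ with second derivative $1$, and it agrees with $u_0$ to first order at $t_*$. Since $u_0''>1$ on $(0,t_*)$, it is at most $u_0(t)$. In both cases $\gamma_N(\Omega-t\xi)\gr(2\Phi(t)-1)^N$.
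\end{proof}

\begin{remark}\label{rem:exact}
With $\Phi$ in place of $2\Phi-1$, Theorem \ref{thm:cone} would be an equality for the orthant, and it would give \eqref{eq:main1} without the factor $\rho_n$. The profile $-\log\Phi$ satisfies the same equations \eqref{eq:ODEt}, but Lemma \ref{lem:Q} fails for it. Indeed, in that case $p\to0$ as $t\to-\infty$, with $b(p)=p-p^2+2p^3+O(p^4)$, so $\dot b$ is strictly convex near zero.
\end{remark}

\subsection{Reverse inequalities for intrinsic volumes}

Let $A\subseteq\R^n$ be a convex body. Let $\Omega\subseteq\R^N$ be the proper cone whose dual $\Omega^*$ is the interior of the cone generated by $A\times\{1\}$, and let $\xi=(0,\dots,0,1)\in\Omega$. Replace $(\Omega,\xi)$ by $(T\Omega,T\xi)$, where $T=H(\xi)^{1/2}$. After this change $H(\xi)=I$. Consider the two bases
\[
K=\{z\in\overline{\Omega^*}:\langle z,\xi\rangle=1\},\qquad
K'=\{y\in\overline\Omega:\langle y,\xi\rangle=1\}.
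\]
Then $K=T^{-1}(A\times\{1\})$. We identify $\xi^\perp$ isometrically with $\R^n$ and define
\[
\wtd A=K-\xi/N .
\]
This is an affine image of $A$. It has the origin in its interior, because $\xi\in\Omega^*$ by Lemma \ref{lem:barrier}(a). For $y,z\in\xi^\perp$ we have $\langle y+\xi/N,z+\xi/N\rangle=\langle y,z\rangle+1/N$, and hence
\begin{equation}\label{eq:polar}
K'-\xi/N=-\frac1N\,\wtd A^\circ .
\end{equation}
By Lemma \ref{lem:barrier}(a), the pair $(\Omega^*,\xi)$ is normalized in the same way as $(\Omega,\xi)$. So every estimate that we prove for $K$ also holds for $K'$.

We begin with the volume. This is the only place where Theorem \ref{thm:entropy} is used.

\begin{proposition}\label{prop:volume}
We have $V_n(K)\gr V_n(\Delta)$.
\end{proposition}

\begin{proof}
For $y\in\Omega$ let $U(y)=\log\int_{\Omega^*}e^{-\langle y,z\rangle}dz$. Under linear maps $U$ transforms in the same way as $F$. In particular, $\langle\nabla U(y),y\rangle=-N$, and $U-F$ is homogeneous of degree zero. The log-concave density $e^{-\langle y,z\rangle-U(y)}$ on $\Omega^*$ has entropy $U(y)+N$ and covariance $\nabla^2U(y)$. Theorem \ref{thm:entropy} therefore gives
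\[
\det\nabla^2U\ls e^{2U}.
\]

We claim that $U\gr F$. First, $U-F$ is bounded below. To see this at a point $y$, we may assume that $H(y)=I$. Then $F(y)=0$, and Lemma \ref{lem:barrier}(d) gives $U(y)\gr\log\omega_N-N-\sqrt N$. Consequently, for $0<\eta<1$, the function $U-F+\eta\psi$ attains its minimum. At a minimizer $\nabla^2U\gr(1-\eta)H$ by \eqref{eq:psi}, and so $e^{2U}\gr(1-\eta)^Ne^{2F}$ there. As $\psi\gr0$, it follows that
\[
U-F+\eta\psi\gr\frac N2\log(1-\eta)\quad\text{on }\Omega .
\]
Letting $\eta\to0$ proves the claim.

Finally, integration over the hyperplanes orthogonal to $\xi$ gives
\[
\frac{n!\,V_n(K)}{\sqrt N}=e^{U(\xi)}\gr e^{F(\xi)}=1 .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:upper}
We have $v_1(K)\ls\E\max_{i\ls N}|g_i|=\rho_nv_1(\Delta)$. Moreover, for all $\alpha>0$ and $r\gr2$,
\begin{equation}\label{eq:Willsbound}
\sum_{k\gr0}\frac{v_k(K)\alpha^k}{k!}\ls\exp\big(\alpha r+CNe^{-r^2/2}\big).
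\end{equation}
\end{proposition}

\begin{proof}
By the definition of $K$,
\begin{equation}\label{eq:level}
h_K(-x)\ls t\quad\Longleftrightarrow\quad x\in\overline\Omega-t\xi .
\end{equation}
So Theorem \ref{thm:cone} says that $\Prob(h_K(g)\ls t)\gr\Prob(\max_i|g_i|\ls t)$ for all $t>0$. Integrating the tails proves the first assertion.

Let $\theta$ be the barycenter of the integrand in \eqref{eq:Wills}, and let $f(x)=\frac12\dist(x+\theta,\alpha K)^2$. Then
\[
f^*(-x)=\tfrac12|x|^2+\alpha h_K(-x)+\langle\theta,x\rangle .
\]
By \eqref{eq:level} and \eqref{eq:J2},
\[
(2\pi)^{-N/2}\int e^{-f^*}\gr e^{-\alpha r}\int_{\Omega-r\xi}e^{-\langle\theta,x\rangle}\,d\gamma_N(x)\gr e^{-\alpha r-J(r\xi,I)} .
\]
Since $r\gr2\gr r_*$, Theorem \ref{thm:aniso} and \eqref{eq:decay} give $J(r\xi,I)\ls Nj(r^{-2})\ls CNe^{-r^2/2}$. Now \eqref{eq:Willsbound} follows from \eqref{eq:Wills} and \eqref{eq:Santalo}.
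\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Propositions \ref{prop:volume} and \ref{prop:upper} give $\vrad(\wtd A)\gr\vrad(\Delta)$ and $w(\wtd A)\ls\rho_nw(\Delta)$. The bound on $\rho_n$ is Lemma \ref{lem:simplex}(a).
\end{proof}

The asymptotic value of $R_{n,1}$ follows from this and Lemma \ref{lem:simplex}(c), because $w(\Delta)\sim\sqrt{(2\log n)/n}$ and $\vrad(\Delta)\sim\sqrt{e/(2\pi n)}$.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $\ell=\log(8n/k)>2$. By \eqref{eq:polar} and Proposition \ref{prop:volume}, it suffices to prove that
\begin{equation}\label{eq:vk}
v_k(K)^{1/k}\ls\Big(1+C\,\frac{\log\ell}\ell\Big)\,v_k(\Delta)^{1/k}.
\end{equation}
Set $r^2=2\ell+2\log\ell$, so that $r>2$ and $Ne^{-r^2/2}\ls k/\ell$.

Suppose first that $k\gr\ell$. Apply \eqref{eq:Willsbound} with $\alpha=k/r$, and use $k!\ls e\sqrt k\,(k/e)^k$. This gives
\[
v_k(K)^{1/k}\ls r\exp\Big(\frac C\ell+\frac{2+\log k}{2k}\Big)\ls r\Big(1+C\,\frac{\log\ell}\ell\Big).
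\]
If instead $k<\ell$, then $\log(2N)\ls\ell+\log k\ls r^2/2$. By \eqref{eq:monotone} and Proposition \ref{prop:upper},
\[
v_k(K)^{1/k}\ls v_1(K)\ls\sqrt{2\log(2N)}\ls r .
\]
In both cases,
\[
v_k(K)^{1/k}\ls\sqrt{2\ell}\,\Big(1+C\,\frac{\log\ell}\ell\Big).
\]

On the other hand, $(k+1)/(n+2)\ls16e^{-\ell}$, while $\Psi(t)\gr ce^{-t^2/2}/t$ for $t\gr1$. If $\ell$ exceeds a suitable absolute constant, Lemma \ref{lem:simplex}(b) therefore gives $v_k(\Delta)^{1/k}\gr\sqrt{2\ell-2\log\ell}$, and \eqref{eq:vk} follows. For the remaining, bounded, values of $\ell$, it follows from $v_k(\Delta)^{1/k}\gr(2\pi)^{-1/2}$.
\end{proof}

\subsection{Application to the $MM^*$-estimate}

\begin{proof}[Proof of Corollary \ref{cor:MM}]
Apply Proposition \ref{prop:upper} to $K$ and to $K'$. By \eqref{eq:polar},
\[
w(\wtd A)\ls\rho_nw(\Delta),\qquad w(\wtd A^\circ)\ls\rho_nNw(\Delta)=\rho_nw(\Delta^\circ).
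\]
Since $Nw(\Delta)^2\sim2\log n$, this proves the upper bound.

Now let $S$ be a simplex with the origin in its interior. Then $S^\circ$ is also a simplex. The Santal\'o point of a simplex is its centroid, so $\vrad(S)\vrad(S^\circ)\gr\vrad(\Delta)\vrad(\Delta^\circ)$. Lemma \ref{lem:simplex}(c), applied to $S$ and to $S^\circ$, gives $w(S)w(S^\circ)\gr w(\Delta)w(\Delta^\circ)$.
\end{proof}

\begin{remark}
Theorem \ref{thm:aniso} also controls all linear images of $K$. Let $T$ be an $N\times N$ matrix with non-zero singular values $\sigma_1\gr\dots\gr\sigma_m$. For $t\gr2\sigma_1$,
\[
\Prob\big(h_K(Tg)>t\big)\ls C\sum_{i\ls m}e^{-t^2/(2\sigma_i^2)} .
\]
Indeed, if $T$ is invertible, the left-hand side is at most $u(t\xi,TT^\top)\ls J(t\xi,TT^\top)$, and Theorem \ref{thm:aniso} and \eqref{eq:decay} apply. The general case follows by approximation. In particular, every orthogonal projection of $\wtd A$ of rank $m$ has $v_1\ls\sqrt{2\log m}+C$, whatever the value of $n$. The same holds for $\wtd A^\circ/N$.
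\end{remark}

\end{document}
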